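\documentclass[12pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cB}{\mathcal B}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cS}{\mathcal S}
\newcommand{\cQ}{\mathcal Q}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title{On non-degeneracy of spectral edges for an arbitrary\\ periodic potential under a generic strain}
\author{Claude}
\date{Autonomous unpublished manuscript}

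\begin{document}
\maketitle

\begin{abstract}
Does a crystal have well defined effective masses at the edges of its spectral gaps? This is now known for a generic periodic potential. Genericity in a function space, however, gives no information about any given model, or about a family of models with finitely many parameters.

We show that in the plane the potential need not be perturbed at all. For \emph{every} bounded real periodic potential and almost every linear deformation of the crystal, each gap edge is attained by one band, at finitely many quasimomenta, and with a non-degenerate Hessian. The same holds for TM waves in a planar photonic crystal with any fixed pattern, for almost all contrasts and deformations. The proof continues a persistent degeneracy through complex quasimomenta to zero coupling, where it is excluded by a sign argument. For edges located at the high symmetry points of the Brillouin zone, non-degeneracy is obtained in all dimensions.
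\end{abstract}

\section{Introduction}\label{S:intro}

The subject of this article is the shape of the dispersion relation of a periodic Schr\"odinger operator near the ends of a spectral gap. One usually assumes that such an end is reached by one band only, at finitely many points, and that the extrema are non-degenerate. The effective mass is defined under this assumption, and results on Green's functions, Liouville theorems and homogenization rely on it (see the survey \cite{Ku}). It is also the hypothesis under which Harrison, Kuchment, Sobolev and Winn \cite{HKSW} proved that an edge located at the high symmetry points of the Brillouin zone stays there under small perturbations. The assertion that the assumption holds generically is known as the spectral edge conjecture (e.g., \cite{CdV}, \cite[Section 6]{HKSW}, \cite[Conjecture 5.25]{Ku}).

The bottom of the spectrum always has the required structure \cite{KS}. For internal edges, Klopp and Ralston \cite{KR} proved that generically only one band is involved. In the plane, Colin de Verdi\`ere \cite{CdV} treated finitely many bands of a generic small potential. Filonov and Kachkovskiy \cite{FK} showed that planar band extrema are always isolated, and Parnovski and Shterenberg \cite{PS} removed degeneracies by adding a potential with a longer period. Recently, Tao and Yang \cite{TY} proved the conjecture in all dimensions, for a residual set of bounded potentials on a fixed lattice.

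All of these non-degeneracy results for internal edges choose a perturbation from an infinite-dimensional space of potentials. They leave open the possibility that a concrete family, such as an optical lattice with a few harmonics or an array of wells of a prescribed form, consists entirely of exceptions. The question we address is \textbf{whether the conjecture holds for each individual potential, if only the geometry of the unit cell is generic.} In the plane this leaves three parameters, namely the two sides of the cell and the angle between them. We prove that the answer is affirmative for every bounded real potential, with no assumption on its size, smoothness, symmetry or Fourier coefficients.

With so few parameters there is no evident transversality to exploit, and our argument is global. It resembles the way in which Dirac points and other band crossings are carried from small coupling constants to almost all of them \cite{FW,KMOW,DL}; the effect of a linear deformation on such crossings is studied in \cite{CW}. In those continuation arguments the quasimomentum is fixed by symmetry. A spectral edge need not lie at a symmetry point \cite{HKSW}. When the coupling changes, its quasimomentum and energy move, may become complex, and could escape to infinity. In the discrete case algebraic geometry gives control of such a continuation \cite{DKS}. Here we need a substitute for it. There is a second difficulty at weak coupling, because for an arbitrary potential any number of terms of the perturbation series may vanish.

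The main theorem is stated in Section \ref{S:strain}. Section \ref{S:fermi} identifies degenerate edges with certain singular points of the complex Fermi curve, and Section \ref{S:where} shows where such points can lie. In Section \ref{S:zero}, a Liouville type argument forces a persistent degeneracy to reach zero coupling at a finite energy. Section \ref{S:weak} excludes it there. The main step is to deform the lattice until a triangle of resonant wave vectors becomes obtuse, and it requires no information about the potential. Sections \ref{S:photonic} and \ref{S:symmetric} treat photonic crystals and symmetry points in any dimension. The last section lists what remains open.

\section{Strained crystals and their spectral edges}\label{S:strain}

Let $V\in L^\infty(\R^d)$ be real and $2\pi\Z^d$-periodic. Deforming the crystal by an invertible matrix $A$ produces the operator $-\Delta+V(A^{-1}y)$. In the variable $x=A^{-1}y$ it becomes
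\begin{equation}\label{E:H}
H_G=-\nabla\cdot G\nabla+V(x),\qquad G=(A^tA)^{-1}.
\end{equation}
Every positive definite matrix $G$ arises in this way. We write $G(\xi,\eta)=\sum G_{ij}\xi_i\eta_j$ and $G(\xi)=G(\xi,\xi)$, without complex conjugation.

For $k$ in the Brillouin zone $B=\R^d/\Z^d$, the Bloch Hamiltonian $H_G(k)=G(-i\nabla+k)+V$ acts on periodic functions. Its eigenvalues $\lambda_1(k)\le\lambda_2(k)\le\dots$ are the band functions, and their ranges fill the spectrum of $H_G$ (e.g., \cite{Ku}). A \emph{spectral edge} is a finite endpoint of a connected component of $\R\setminus\sigma(H_G)$.

\begin{definition}\label{D:regular}
A spectral edge $\lambda$ is called {\bf regular} if, whenever $\lambda_j(k)=\lambda$, this eigenvalue of $H_G(k)$ is simple and the Hessian of $\lambda_j$ at $k$ is non-degenerate.
\end{definition}

A regular edge is attained only by the band adjacent to the gap. Since non-degenerate extrema are isolated, it is attained at finitely many points of $B$.

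We call a set {\bf thin} if it is contained in a countable union of real-analytic submanifolds of positive codimension. A thin set has measure zero and is of the first Baire category. The zero set of a non-zero real-analytic function on a domain is thin.

\begin{theorem}\label{T:main}
Let $d=2$, and let $V$ be any bounded real periodic potential. Then, for all positive definite $G$ outside a thin set, all spectral edges of $H_G$ are regular. For the same $G$, every local extremum of a band function at which the eigenvalue is simple is non-degenerate.
\end{theorem}

One of the three parameters is the coupling constant. Indeed, on dividing \eqref{E:H} by $G_{11}$ we obtain an operator
\begin{equation}\label{E:Hg}
-\nabla\cdot G\nabla+gV\quad\mbox{with}\quad G_{11}=1,
\end{equation}
in which $G$ describes only the shape of the cell. We prove the theorem for the family \eqref{E:Hg} with $g\in\R$. By Sard's theorem, it follows that for almost every shape only countably many $g$ are exceptional. After rescaling $g$, we may and will assume that $\|V\|_\infty\le1$. Until Section \ref{S:symmetric} the dimension is two.

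\section{The complex Fermi curve}\label{S:fermi}

\subsection{Complex parameters}

Let $\cS=\{\tau=(\tau_+,\tau_-)\in\C^2:\im\tau_+>0>\im\tau_-\}$. For $\tau\in\cS$ put
\begin{equation}\label{E:factor}
G(\xi)=\xi_+\xi_-,\qquad \xi_\pm=\xi_1+\tau_\pm\xi_2 .
\end{equation}
This quadratic form is non-degenerate. We call $\tau$ \emph{real} if $\tau_-=\overline{\tau_+}$. The real $\tau$ give exactly the positive definite forms with $G_{11}=1$. A holomorphic function of $(g,\tau)$ that vanishes at all real points near a given real point vanishes in a complex neighborhood of that point.

We call a positive definite form, and the corresponding $\tau$, \emph{irrational} if the entries $G_{ij}$, $i\le j$, are linearly independent over $\mathbb Q$. Such $\tau$ are dense among the real ones.

Let $q=(k,\lambda,g,\tau)\in\C^2\times\C\times\C\times\cS$. In the basis of plane waves $e^{im\cdot x}$, $m\in\Z^2$, the Bloch Hamiltonian of \eqref{E:Hg} minus $\lambda$ is
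\[
M(q)=\diag(p_m)+gV,\qquad p_m=G(k+m)-\lambda,\qquad V_{mn}=\widehat V(m-n).
\]
It is self-adjoint for real $q$. An integer shift of $k$ only relabels the basis.

\subsection{Local equations}\label{SS:local}

Take a finite set $R\subset\Z^2$ such that $p_m\ne0$ and $|p_m|\ge2|g|$ for $m\notin R$. Let $M'=P'+gV'$ be the block of $M$ on the complement $R'$ of $R$, where $P'=\diag(p_m)_{m\in R'}$. Then
\begin{equation}\label{E:inverse}
M'^{-1}=(1+gP'^{-1}V')^{-1}P'^{-1}=P'^{-1}(1+gV'P'^{-1})^{-1},
\end{equation}
and the inverses of the two brackets have norms at most $2$. The Schur complement
\begin{equation}\label{E:schur}
S=\diag(p_m)_{m\in R}+T,\qquad T=gV_{RR}-g^2V_{RR'}M'^{-1}V_{R'R},\qquad \|T\|\le2|g|,
\end{equation}
is a finite matrix. It is holomorphic near the given point and Hermitian for real $q$, and $\dim\ker S=\dim\ker M$. We set $D=\det S$. Enlarging $R$ multiplies $D$ by a non-vanishing holomorphic function, so the germ of $D$ is defined up to such a factor. For fixed $(\lambda,g,\tau)$, the equation $D=0$ defines the complex \emph{Fermi curve}. Below, $\nabla$ and $\Hess$ applied to these functions refer to the variable $k$.

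We add a direction $v$ to the variables and work on the manifold
\[
\cQ=(\C^2/\Z^2)\times\C\times\C\times\cS\times\C P^1
\]
of pairs $(q,v)$. It contains the following closed analytic subsets:
\begin{align*}
\cB&=\{D=0,\ \ \nabla D=0,\ \ (\Hess D)v=0,\ \ (v\cdot\nabla)^3D=0\},\\
\cO&=\{D\mbox{ vanishes in $k$ to order at least }4\}\subset\cB,\\
\cK&=\{\dim\ker M\ge2\}.
\end{align*}
These conditions do not change when $D$ is multiplied by a non-vanishing function.

\subsection{Degenerate edges as singular points}

\begin{lemma}\label{L:edge}
Let $q$ be real.
\begin{enumerate}
\item If $\lambda=\lambda_j(k)$ is a simple eigenvalue and $k$ is a degenerate local extremum of $\lambda_j$, then $(q,v)\in\cB\setminus\cK$ for some $v$.
\item If $\lambda$ is a spectral edge and a multiple eigenvalue at $k$, then $(q,v)\in\cO$ for all $v$.
\end{enumerate}
\end{lemma}

\begin{proof}
At real points $\partial_\lambda S=-1-g^2V_{RR'}M'^{-2}V_{R'R}$ is negative definite. Hence the order of vanishing of $D$ in $\lambda$ equals the multiplicity $r$ of the eigenvalue.

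If $r=1$, then $D$ is a non-vanishing multiple of $\lambda_j(\cdot)-\lambda$. Take a real $v\neq0$ in the kernel of $\Hess\lambda_j(k)$. As $k$ is an extremum, the third derivative along $v$ vanishes as well.

In the second case fix a real vector $w$. By Rellich's theorem \cite{Kato}, the $r$ eigenvalues near $\lambda$ at the quasimomentum $k+tw$ are given by analytic functions $\mu_1(t),\dots,\mu_r(t)$. None of them enters the gap, so $\mu_i(t)-\lambda=O(t^2)$. By the Weierstrass preparation theorem, $D(k+tw)$ is a non-vanishing multiple of $\prod_i(\mu_i(t)-\lambda)=O(t^4)$. Since $w$ is arbitrary, the claim follows.
\end{proof}

\section{Where can degenerate singular points lie?}\label{S:where}

We call $q$ \emph{ordinary} if at least one of $D$, $\nabla D$, $\det\Hess D$ is non-zero at $q$. No point of $\cB$ lies over an ordinary $q$. In this section $c$ and $C$ denote positive constants that are uniform for $\tau$ in compact subsets of $\cS$.

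For real $a$ we have $c|a|\le|a_\pm|\le C|a|$. For complex $\xi$, both $\max|\xi_\pm|$ and $|\nabla G(\xi)|$ are comparable to $|\xi|$. Moreover, $c|\re\xi|-C|\im\xi|\le\min|\xi_\pm|\le|G(\xi)|^{1/2}$. Therefore
\begin{equation}\label{E:size}
|k+m|\le C(\Theta+|p_m|^{1/2}),\qquad\mbox{where}\quad\Theta=1+|\im k|+|\lambda|^{1/2}.
\end{equation}

\subsection{One or two resonant waves}

We fix a threshold $K>0$ and assume in this subsection that $|g|\le K/200$. If $|p_m|>K/2$ for all $m$, then $M$ is invertible and $q$ is ordinary.

\begin{lemma}\label{L:one}
Suppose that $|p_m|\le K/2$ for exactly one $m$, and that
$|g|^2(1+\sqrt K)\,\Theta<cK^2|\im k|$ with a sufficiently small $c$. Then $q$ is ordinary.
\end{lemma}

\begin{proof}
With $R=\{m\}$ we have $D=p_m+T$ and
$\nabla T=g^2V_{RR'}M'^{-1}(\nabla P')M'^{-1}V_{R'R}$.
By \eqref{E:inverse} and \eqref{E:size},
\[
|\nabla T|\le C|g|^2\sup_{n\ne m}\frac{|k+n|}{|p_n|^2}\le C|g|^2\,\frac{(1+\sqrt K)\Theta}{K^2}.
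\]
On the other hand, $|\nabla p_m|\ge c|\im k|$. Thus $\nabla D\ne0$.
\end{proof}

\begin{lemma}\label{L:two}
Suppose that $|p_m|,|p_n|\le K/2$ at $q$, where $b=n-m\ne0$. Assume that, for the same $(\lambda,g,\tau)$,
\begin{enumerate}
\item[(i)] at every quasimomentum where $|p_m|,|p_n|<K$, one has $|p_l|\ge K$ for all $l\ne m,n$;
\item[(ii)] $J(x,y)=(y-x-G(b))^2-4(\lambda+x)G(b)$ does not vanish for $|x|,|y|<K$.
\end{enumerate}
Then $q$ is ordinary.
\end{lemma}

\begin{proof}
Put $x=p_m$, $y=p_n$ and $\xi=k+m$. By \eqref{E:factor}, the numbers $\xi_+b_-$ and $\xi_-b_+$ have sum $y-x-G(b)$ and product $(\lambda+x)G(b)$. So $k\mapsto(x,y)$ is a double covering of $\C^2$, branched along $J=0$. By (ii), we can use $(x,y)$ as coordinates on a neighborhood of $k$ that is mapped onto the whole bidisc $|x|,|y|<K$.

By (i), the choice $R=\{m,n\}$ is admissible throughout this neighborhood. Then \eqref{E:schur} gives $D=xy+E$ with $|E|\le5|g|K$. By Cauchy's estimates, the second derivatives of $E$ at our point do not exceed $40|g|/K\le1/5$. Hence the Hessian of $D$ in the coordinates $(x,y)$ is non-degenerate. If $\nabla D=0$, this property does not depend on the coordinates.
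\end{proof}

\subsection{Large quasimomenta}

Far from the real space, a planar Fermi curve has only ordinary double points. This is a familiar part of its asymptotic description \cite{Kr,FKT}, and related estimates are used in \cite{FK}. We need a version with complex parameters.

\begin{proposition}\label{P:far}
If $(\lambda,g,\tau)$ stays in a compact set and $|\im k|$ is large enough, then $q$ is ordinary. Consequently, the projection $\cB\to\C^2\times\cS$ to the variables $(\lambda,g,\tau)$ is proper.
\end{proposition}

\begin{proof}
Take $K=1+200\max|g|$, and let the constants depend on the compact set. If $|p_m|<K$, then $|(k+m)_+(k+m)_-|\le C$. One of the two factors has modulus at least $c|\im k|$, and so the other has modulus at most $C/|\im k|$. Since $|b_\pm|\ge c$ for non-zero $b\in\Z^2$, each of the factors can be that small for only one $m$. Thus for large $|\im k|$ at most two of the $p_m$ satisfy $|p_m|<K$.

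If exactly one $p_m$ satisfies $|p_m|\le K/2$, Lemma \ref{L:one} applies. Suppose that two do, with $(k+m)_+$ and $(k+n)_-$ small. Then $b_-=(k+n)_--(k+m)_-$ shows that $|b|\ge c|\im k|$. Hence $|G(b)|$ is large, and (ii) holds. At any $k'$ where $|p_m|,|p_n|<K$, inequality \eqref{E:size} gives $|b|\le C(1+|\im k'|)$. So $|\im k'|$ is large too, and (i) holds. Now Lemma \ref{L:two} applies.
\end{proof}

\subsection{Energies off the positive axis}

The next estimate is uniform in both $k$ and $\lambda$, which is essential for us. Let
\[
\varphi(\lambda)=\frac{\dist(\lambda,[0,\infty))}{1+|\lambda|}\in[0,1).
\]

\begin{proposition}\label{P:angle}
For each real $\tau$ there is $c_0>0$ such that $|g|\ge c_0\varphi(\lambda)^2$ at all points of $\cB$ with this value of $\tau$.
\end{proposition}

\begin{proof}
Let $\varphi=\varphi(\lambda)>0$ and $K=c_1\varphi$, with $c_1\le1/2$ to be chosen. We first show that at any $k$ at most two of the $p_m$ satisfy $|p_m|<K$.

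Suppose that $|p_m|<K$, and write $k+m=a+i\eta$ with real $a,\eta$. By \eqref{E:size}, $|a|\le C\Theta$. Since $G(a)\ge0$,
\[
\tfrac12\varphi\,(1+|\lambda|)\le|G(a+i\eta)-G(a)|\le C\Theta|\eta| .
\]
Either $|\eta|\ge\Theta/2$, or $\Theta^2\le8(1+|\lambda|)$. In both cases
\begin{equation}\label{E:eta}
|\im k|=|\eta|\ge c\varphi\Theta,
\end{equation}
with $c$ independent of $c_1$.

Now suppose that $|p_m|,|p_{m+b}|,|p_{m+b'}|<K$ for three distinct indices. Then $|b|,|b'|\le C\Theta$. Also $\im(p_{m+b}-p_m)=2G(b,\eta)$, so $|G(b,\eta)|\le K$, and likewise for $b'$. By \eqref{E:eta},
\[
|\det(b,b')|\le C\Theta K/|\eta|\le Cc_1 .
\]
For small $c_1$ this integer vanishes, and the three indices lie on a lattice line $m+\Z b_0$. The function $j\mapsto p_{m+jb_0}$ is a quadratic polynomial with leading coefficient $G(b_0)\ge c$. This coefficient equals the second divided difference at three distinct integers, which is at most $2K$ in modulus. For small $c_1$ this is a contradiction.

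Thus condition (i) of Lemma \ref{L:two} always holds. So does (ii) for small $c_1$, because $J/G(b)=G(b)-4\lambda+O(K)$ and $|G(b)-4\lambda|\ge4\varphi$. Fix such a $c_1$, and let $|g|<c_0\varphi^2$ with a small $c_0$. Then $|g|\le K/200$, and \eqref{E:eta} gives the inequality required in Lemma \ref{L:one}. Hence $q$ is ordinary for every $k$.
\end{proof}

\section{Continuation to zero coupling}\label{S:zero}

The facts about analytic sets used from now on can be found in \cite{Ch}.

\begin{definition}
A closed irreducible analytic set $\Sigma\subset\cB$ is called {\bf persistent} if its projection to the variables $(g,\tau)$ contains a complex neighborhood of a real point.
\end{definition}

A persistent set has dimension at least three.

\begin{lemma}\label{L:thin}
If a closed irreducible analytic set $\Sigma\subset\cB$ is not persistent, then the real points in its projection to $(g,\tau)$ form a thin set.
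\end{lemma}

\begin{proof}
Decompose $\Sigma$ into countably many complex manifolds on each of which the projection has constant rank. A piece of rank three has an open image, which by assumption contains no real point. The image of any other piece is covered by countably many complex submanifolds of positive codimension. The real points of such a submanifold lie locally in the zero set of a non-zero real-analytic function.
\end{proof}

A closed analytic curve in $\C^2$ can miss the line $g=0$, as $\lambda g=1$ and $g=e^\lambda$ do. Proposition \ref{P:angle} prevents this. The proof uses Hartogs' device of maximizing over the fibers of an analytic set.

\begin{lemma}\label{L:liouville}
Let $Z\subset\C^2$ be a closed irreducible analytic curve in the variables $(\lambda,g)$. Suppose that $g$ is not constant on $Z$ and that $|g|\ge c_0\varphi(\lambda)^2$ on $Z$. Then $Z$ contains a point with $g=0$.
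\end{lemma}

\begin{proof}
Assume the contrary. Then $Z$ is not a line $\lambda=\mathrm{const}$, so $\lambda$ is not constant on any local branch of $Z$. Define
\[
u(\lambda)=\max\{|g|^{-1/4}:(\lambda,g)\in Z\},
\]
with $u(\lambda)=0$ if the fiber is empty. Since $Z$ is closed and misses $g=0$, the maximum is attained, and $u$ is finite and upper semicontinuous on $\C$.

Suppose that the maximum for $\lambda_0$ is attained at $g_0$. A branch of $Z$ through $(\lambda_0,g_0)$ has the form $\lambda=\lambda_0+t^r$, $g=g(t)$. We have $u(\lambda_0+t^r)\ge|g(t)|^{-1/4}$, with equality at $t=0$. Averaging over small circles $|t|=\mathrm{const}$ gives the sub-mean value inequality for $u$ at $\lambda_0$. Where $u=0$ this inequality is trivial. Thus $u$ is subharmonic on $\C$.

On the disc with center $\lambda$ and radius $\rho=1+|\lambda|$ we have
\[
u(\lambda')\le C\varphi(\lambda')^{-1/2}\le C\,(2\rho/|\im\lambda'|)^{1/2}.
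\]
The mean value of the right-hand side over this disc is bounded independently of $\lambda$. So $u$ is bounded, and by Liouville's theorem for subharmonic functions it is constant. Then $|g|^{-1/4}$ attains its maximum on $Z$. Hence $g$ is constant on $Z$, which is a contradiction.
\end{proof}

\begin{proposition}\label{P:zero}
Every persistent set $\Sigma$ contains a point at which $g=0$ and $\tau$ is real and irrational.
\end{proposition}

\begin{proof}
By Proposition \ref{P:far} and Remmert's proper mapping theorem, the projection $Y$ of $\Sigma$ to the variables $(\lambda,g,\tau)$ is a closed analytic set. By persistence, there is an irrational $\tau_0$ such that $g$ takes uncountably many values on the slice $Y\cap\{\tau=\tau_0\}\subset\C^2$. This slice is a proper analytic subset of $\C^2$ by Proposition \ref{P:angle}. One of its countably many irreducible components is therefore a curve on which $g$ is not constant. It remains to apply Proposition \ref{P:angle} and Lemma \ref{L:liouville} to this curve.
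\end{proof}

\section{The weak coupling limit}\label{S:weak}

The goal of this section is the following statement.

\begin{proposition}\label{P:weak}
Every persistent set is contained in $\cK$. No persistent set is contained in $\cO$.
\end{proposition}

The inclusion in $\cK$ will be checked near a single point, and for real parameters only.

\begin{lemma}\label{L:test}
Let $\Sigma$ be persistent, and let $z\in\Sigma$ lie over a real point $(0,\tau)$. Suppose that $z$ is isolated in the fiber of $\cB$ over $(0,\tau)$. Suppose also that all points of $\cB$ near $z$ with real $g$ and real shape parameter belong to $\cK$. Then $\Sigma\subset\cK$.
\end{lemma}

\begin{proof}
Since $z$ is isolated in its fiber, there are small neighborhoods $U$ of $z$ and $W$ of $(0,\tau)$, with $W$ connected, such that the projection $\Sigma\cap U\to W$ is finite and proper. Such a map takes analytic sets to analytic sets of the same dimension. Hence $\dim\Sigma=3$ and the map is onto. The image of $\Sigma\cap\cK\cap U$ is analytic and contains all real points of $W$, so it equals $W$. Therefore $\dim(\Sigma\cap\cK)=3$, and the claim follows from irreducibility.
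\end{proof}

Let $\Sigma$ be persistent, and let $z_0=(k_0,\lambda_0,0,\tau_0,v_0)\in\Sigma$ be the point given by Proposition \ref{P:zero}. Near $z_0$ we take $R=\{m:p_m=0\mbox{ at }z_0\}$. For $g=0$ we then have $D=\prod_{m\in R}p_m$.

The set $R$ has at most three elements. Indeed, no three of them are collinear, because $m\mapsto p_m$ has degree two on each lattice line. Suppose that $m_1,\dots,m_4\in R$ are distinct. Choose integers $c_i$, not all zero, with $\sum c_i=0$ and $\sum c_im_i=0$. Then $\sum c_iG(m_i)=\sum c_ip_{m_i}=0$. As $G$ is irrational, $\sum c_iQ(m_i)=0$ for every polynomial $Q$ of degree at most two. Taking for $Q$ the product of the equations of the lines $m_1m_2$ and $m_1m_3$, we get $c_4=0$. Then $m_1,m_2,m_3$ are collinear, which is impossible.

The set $R$ has at least two elements, since $z_0\in\cB$ and a single $p_m$ has a non-degenerate Hessian. It follows that $k_0+m\ne0$ for $m\in R$: otherwise $\lambda_0=0$ and $G(n-m)=0$ for another $n\in R$. So each factor $p_m$ has a non-zero gradient, and $D$ vanishes to order two or three. In particular $z_0\notin\cO$, which proves the second claim of Proposition \ref{P:weak}. For the first claim we consider the two cases separately.

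\subsection{The case of two waves}\label{SS:two}

After an integer shift of $k$, let $R=\{0,b\}$. The Hessian of $p_0p_b$ is degenerate only if the two gradients are parallel. Then $k_0$ is a multiple of $b$, and $G(k_0)=G(k_0+b)$ gives
\[
k_0=-b/2,\qquad\lambda_0=G(b)/4 .
\]
Write $k=-b/2+\kappa$. For all values of the other parameters, $M_{mn}(\kappa)=M_{b-n,\,b-m}(-\kappa)$. Consequently,
\begin{equation}\label{E:even}
S_{bb}(\kappa)=S_{00}(-\kappa),\qquad S_{0b}(\kappa)=S_{0b}(-\kappa),\qquad S_{b0}(\kappa)=S_{b0}(-\kappa),
\end{equation}
and $D$ is even in $\kappa$. The following lemma holds, with the same proof, in any dimension $d$.

\begin{lemma}\label{L:half}
Let $(\lambda,g,G)$ be real and close to the values at $z_0$. If $\dim\ker M=1$ at $\kappa=0$, then $\Hess D$ is non-degenerate there.
\end{lemma}

\begin{proof}
At $\kappa=0$ put $\nu=S_{00}=S_{bb}$ and $\ell=\nabla S_{00}=-Gb+O(g^2)$. The matrix $S$ is Hermitian of rank one, so $|S_{0b}|=|S_{b0}|=|\nu|\ne0$. The $k$-derivatives of $T$ are $O(g^2)$, and \eqref{E:even} gives
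\[
\Hess D=\nu N-2\ell\ell^t,\qquad N=4G+O(g^2).
\]
Hence $\det\Hess D=\nu^{d-1}(\nu-2\ell^tN^{-1}\ell)\det N$. This is non-zero, because $\nu$ is small and $2\ell^tN^{-1}\ell$ is close to $G(b)/2$.
\end{proof}

For $(\lambda,g,\tau)=(\lambda_0,0,\tau_0)$ we have $D=G(\kappa)^2-G(b,\kappa)^2$. In suitable linear coordinates this is $(s^2+y^2)^2-G(b)y^2$, whose gradient has an isolated zero of multiplicity three at the origin. For nearby parameters, $D$ therefore has three critical points near $\kappa=0$, counted with multiplicity. A degenerate critical point has multiplicity at least two. If it were located at $\kappa\ne0$, there would be a second one at $-\kappa$, and the total would be at least four. Thus $\kappa=0$ at all points of $\cB$ near $z_0$.

Over $(0,\tau_0)$ this forces $\lambda=\lambda_0$ and determines $v$. So $z_0$ is isolated in its fiber. Over any nearby real $(g,\tau)$, the number $\lambda$ is an eigenvalue of a self-adjoint operator and hence is real. By Lemma \ref{L:half}, the point lies in $\cK$. Now Lemma \ref{L:test} gives $\Sigma\subset\cK$.

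\subsection{The case of three waves}\label{SS:three}

Let $R=\{m_1,m_2,m_3\}$. For every $\tau\in\cS$, the equations $p_{m_1}=p_{m_2}=p_{m_3}=0$ have a unique solution $(k(\tau),\lambda(\tau))$, which is holomorphic in $\tau$. For real $\tau$, the point $-k(\tau)$ is the circumcenter of the triangle $m_1m_2m_3$ in the metric $G$. As above, the gradients
\[
\ell_j=\nabla p_{m_j}=2G\,(k(\tau)+m_j)
\]
never vanish. Define $v_j(\tau)\in\C P^1$ by $\ell_j\cdot v_j=0$, and let $\Gamma_j\subset\cQ$ be the graph
\[
\Gamma_j=\{z_j(\tau)=(k(\tau),\lambda(\tau),0,\tau,v_j(\tau)):\tau\in\cS\}.
\]

Suppose that $\tau$ is irrational. Then no fourth $p_m$ vanishes at $z_j(\tau)$. Also, the triangle has no right angle, and so the $\ell_j$ are pairwise non-parallel. Hence, for $g=0$, nearby points where at most two of the $p_{m_j}$ vanish are ordinary. Where all three vanish, the cubic part of $D$ is $\prod_j(\ell_j\cdot v)$. It follows that $\cB\cap\{g=0\}$ coincides with $\Gamma_j$ near $z_j(\tau)$. In particular, $z_j(\tau)$ is isolated in its fiber.

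We number the vertices so that $z_0=z_3(\tau_0)$. The set $\Sigma\cap\{g=0\}$ has dimension at least two at $z_0$, so it contains an open piece of $\Gamma_3$. As $\cS$ is connected, \emph{the whole graph $\Gamma_3$ lies in $\Sigma$}. We are therefore free to choose the shape of the triangle.

Choose an irrational $\tau_1$ for which the angle at $m_3$ is obtuse. Let $\rho_j$ be the barycentric coordinates of the circumcenter for this shape. They are positive multiples of the sines of the doubled angles, so
\begin{equation}\label{E:rho}
\sum\rho_j=1,\qquad\sum\rho_j\ell_j=0,\qquad\rho_1>0,\quad\rho_2>0,\quad\rho_3<0 .
\end{equation}
By Lemma \ref{L:test}, it remains to prove the following.

\begin{lemma}\label{L:obtuse}
All points of $\cB$ near $z_3(\tau_1)$ with real $(g,\tau)$ belong to $\cK$.
\end{lemma}

\begin{proof}
Suppose that points $(k_n,\lambda_n,g_n,\tau^{(n)},v^{(n)})\in\cB\setminus\cK$ with real $(g_n,\tau^{(n)})$ converge to $z_3(\tau_1)$. We pass to subsequences when needed. We will show that $(k_n,\lambda_n)$ cannot be real for large $n$, and then that it has to be.

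\emph{Step 1. The points are not real.} At a real point outside $\cK$, the matrix $S$ is Hermitian of rank two. Its adjugate is a non-zero multiple of $ww^*$, where $w$ is a unit vector in its kernel. So $\nabla D=0$ means that $w^*(\nabla S)w=0$. In the limit we would get $\sum|w_j|^2\ell_j=0$ and $\sum|w_j|^2=1$. The $\ell_j$ are affinely independent, so $|w_3|^2=\rho_3<0$, which is impossible.

\emph{Step 2. Rescaling.} The differentials of the three diagonal entries of $S$ with respect to $(k,\lambda)$ are close to the independent vectors $(\ell_j,-1)$. By the implicit function theorem, for the parameters $(g_n,\tau^{(n)})$ these entries vanish at a real point $(k_n^*,\lambda_n^*)$, which tends to $(k(\tau_1),\lambda(\tau_1))$. Put
\[
\sigma_n=\|S(k_n^*,\lambda_n^*)\|+|(k_n,\lambda_n)-(k_n^*,\lambda_n^*)| .
\]
Then $\sigma_n\to0$, and $\sigma_n>0$ by Step 1. Introduce the variables $(\kappa,e)$ by $(k,\lambda)=(k_n^*,\lambda_n^*)+\sigma_n(\kappa,e)$. The derivatives of $T$ in $(k,\lambda)$ are $O(g_n^2)$. Hence, locally uniformly in $(\kappa,e)\in\C^3$,
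\[
\sigma_n^{-1}S\to\diag(\ell_j\cdot\kappa-e)+L,
\]
where $L$ is a constant Hermitian matrix with zero diagonal. The rescaled points $(k_n,\lambda_n)$ converge to some $(\kappa_0,e_0)$, and
\begin{equation}\label{E:norm}
\|L\|+|(\kappa_0,e_0)|=1 .
\end{equation}

We use the real linear coordinates $x_j=\rho_j(\ell_j\cdot\kappa-e)$. By \eqref{E:rho}, $x_1+x_2+x_3=-e$. So derivatives in $k$ become derivatives along the planes $x_1+x_2+x_3=\mathrm{const}$, and $v_3(\tau_1)$ becomes the direction $(1,-1,0)$. The functions $F_n=\rho_1\rho_2\rho_3\sigma_n^{-3}D$ are real for real $x$ and converge to
\[
F=x_1x_2x_3-A_1x_1-A_2x_2-A_3x_3+A_0 .
\]
Here $A_1=\rho_2\rho_3|L_{23}|^2$, $A_2=\rho_1\rho_3|L_{13}|^2$, $A_3=\rho_1\rho_2|L_{12}|^2$, and $A_0=2\rho_1\rho_2\rho_3\re(L_{12}L_{23}L_{31})$. In particular,
\begin{equation}\label{E:signs}
A_1\le0,\qquad A_2\le0,\qquad A_3\ge0,\qquad A_0^2\le4A_1A_2A_3 .
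\end{equation}

\emph{Step 3. The limiting cubic.} The equations of $\cB$ pass to the limit. At the limit point, $F=0$, and the two vectors
\begin{align*}
\nabla_xF&=(x_2x_3-A_1,\ x_1x_3-A_2,\ x_1x_2-A_3),\\
(\Hess_xF)(1,-1,0)&=(-x_3,\ x_3,\ x_2-x_1)
\end{align*}
are multiples of $(1,1,1)$. The second condition gives $x_3=0$ and $x_1=x_2$; denote this common value by $\alpha$. The other conditions then give
\[
A_1=A_2,\qquad\alpha^2=A_3-A_1,\qquad A_0=2A_1\alpha .
\]
The last inequality in \eqref{E:signs} becomes $A_1^2(A_3-A_1)\le A_1^2A_3$, that is, $A_1^3\ge0$. Since $A_1\le0$, we conclude that $A_0=A_1=A_2=0$ and $\alpha^2=A_3$. So $\alpha$ is real, and $\alpha\ne0$ by \eqref{E:norm}. Thus $F=x_3(x_1x_2-\alpha^2)$, and the limit point is $(\alpha,\alpha,0)$.

\emph{Step 4. The points are real.} Make the real affine substitution
\[
x_1=\alpha+y+s,\qquad x_2=\alpha+y-s,\qquad x_3=\nu-2y .
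\]
Here $\nu=-e-2\alpha$ depends on the energy only, and $F=(\nu-2y)(2\alpha y+y^2-s^2)$. In the coordinates $(s,y)$ we have $v^{(n)}=(1,\theta_n)$ with $\theta_n\to0$. To a function $f(s,y,\nu)$ we assign the map of four variables
\[
\Phi[f](s,y,\nu,\theta)=\bigl(f_y,\ \ f_{ss}+\theta f_{sy},\ \ f_{sy}+\theta f_{yy},\ \ (\partial_s+\theta\partial_y)^3f\bigr).
\]
By the definition of $\cB$, our rescaled points are zeros of $\Phi[F_n]$, and they tend to the origin. The map $\Phi[F]$ vanishes at the origin, and its linear part there is
\[
(2\alpha\nu-8\alpha y,\ \ -2\nu+4y,\ \ 4s-8\alpha\theta,\ \ 12\theta).
\]
This is invertible, since $\alpha\ne0$. The holomorphic maps $\Phi[F_n]$ converge to $\Phi[F]$ locally uniformly. So for large $n$ each of them has exactly one zero in a fixed small ball about the origin. As $\Phi[F_n]$ commutes with complex conjugation, this zero is real. Thus $(k_n,\lambda_n)$ is real, contrary to Step 1.
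\end{proof}

This completes the proof of Proposition \ref{P:weak}.

\subsection{Proof of Theorem \ref{T:main}}

Suppose that one of the conclusions fails for the operator \eqref{E:Hg} at a real $(g,\tau)$. By Lemma \ref{L:edge}, there is a point over $(g,\tau)$ that lies in $\cO$ or in $\cB\setminus\cK$. In the first case take an irreducible component of $\cO$ through this point, and in the second an irreducible component of $\cB$. By Proposition \ref{P:weak}, this component is not persistent. There are only countably many components, so by Lemma \ref{L:thin} all such $(g,\tau)$ form a thin set.\qed

\section{Photonic crystals}\label{S:photonic}

For in-plane TM waves in a two-dimensional photonic crystal, the Maxwell system reduces to a scalar equation (e.g., \cite{JJWM}). Let the permittivity be $\varepsilon=1+\delta\chi$, where $\chi$ is a fixed bounded real periodic function. The contrast $\delta$ runs over the open interval on which $\operatorname{ess\,inf}\varepsilon>0$. For instance, $\chi$ can be the characteristic function of any periodic array of inclusions. After a strain, the spectral problem is
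\begin{equation}\label{E:TM}
-\nabla\cdot G\nabla u=\Lambda\varepsilon u,
\end{equation}
where $\Lambda$ is the squared frequency. Definition \ref{D:regular} applies to its band functions $\Lambda_j(k)$.

\begin{theorem}\label{T:TM}
For every $\chi$ and almost every pair $(\delta,G)$, all positive spectral edges of \eqref{E:TM} are regular.
\end{theorem}

\begin{proof}
Multiplying $G$ by a constant only rescales the spectrum, so let $G_{11}=1$. Let $E_j(k,\Lambda)$ be the band functions of the Schr\"odinger operator $-\nabla\cdot G\nabla-\Lambda\varepsilon$. They decrease strictly in $\Lambda$, and $\Lambda_j(k)$ is the unique zero of $E_j(k,\cdot)$. Hence, if $\Lambda>0$ is a spectral edge of \eqref{E:TM}, then $0$ is a spectral edge of this Schr\"odinger operator. It is attained at the same points and with the same multiplicities. At a point of multiplicity one, differentiating $E_j(k,\Lambda_j(k))=0$ shows that the Hessians of $E_j$ and $\Lambda_j$ differ by a positive factor.

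So an irregular edge $\Lambda$ of \eqref{E:TM} is an irregular edge of \eqref{E:Hg} with $V=\chi$ and $g=-\delta\Lambda$. By Theorem \ref{T:main}, $(g,\tau)$ lies in a fixed set of measure zero. Moreover, $\Lambda=h(g,\tau)$, where $h$ is the minimum or the maximum of one of the band functions of \eqref{E:Hg}. There are countably many such functions $h$, and they are locally Lipschitz by the min-max principle. On the set where $h>0$, the map $(g,\tau)\mapsto(-g/h,\tau)=(\delta,\tau)$ is a locally Lipschitz map between three-dimensional spaces. It therefore preserves sets of measure zero.
\end{proof}

\section{Edges at the symmetry points in any dimension}\label{S:symmetric}

Let $X=(\frac12\Z^d)/\Z^d\subset B$ be the set of high symmetry points. For an edge located on $X$ the quasimomentum does not move. Then the real continuation in the coupling constant used in \cite{FW,DL} is sufficient. It works in all dimensions and for an explicit set of lattices.

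\begin{theorem}\label{T:X}
Let $d\ge2$, let $G$ be irrational, and let $V$ be any bounded real periodic potential. For all but countably many $g\in\R$, the operator $-\nabla\cdot G\nabla+gV$ has the following property. If a spectral edge is attained at a point $k_0\in X$, then it is a simple eigenvalue there, and the Hessian of the band function at $k_0$ is non-degenerate.
\end{theorem}

\begin{proof}
Fix $k_0\in X$, and let $H(k,g)$ be the Bloch Hamiltonian. The eigenvalues of $H(k_0,g)$ are given by distinct real-analytic functions $\mu_i(g)$ on $\R$, with analytic projections $\Pi_i(g)$ \cite[Chapter VII]{Kato}. Since $|\mu_i'|\le\|V\|_\infty$, each branch meets the others only on a discrete set of $g$. We discard all these values.

At $g=0$ the eigenvalues are $G(\xi)$, $\xi\in k_0+\Z^d$. By irrationality, $G(\xi)=G(\xi')$ only if $\xi'=\pm\xi$. So each $\Pi_i$ has rank one or two.

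Suppose that the rank is two. The operator $\Pi_i(\nabla_kH)\Pi_i$ is analytic in $g$. It is non-zero at $g=0$, and hence outside a discrete set. Where it is non-zero, some eigenvalue passes through $\mu_i$ with non-zero slope as $k$ moves along a line through $k_0$. Then $\mu_i$ is not a spectral edge.

Suppose that the rank is one. By second order perturbation theory, the Hessian determinant of the band function at $k_0$ is meromorphic in $g$ near $\R$, with possible poles where $\mu_i$ meets another branch. It is non-zero for small $g\ne0$. For $\xi=0$ this follows by continuity, and for $\xi\neq0$ from Lemma \ref{L:half} with $b=-2\xi$. Hence its zeros are discrete.
\end{proof}

For these $G$ and $g$, a spectral edge attained only on $X$ automatically satisfies the genericity hypothesis of \cite[Section 6]{HKSW}. By the single edge case of the stability theorem proved there, it stays on $X$ under small real periodic perturbations of the potential.

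\section{Final remarks}\label{S:remarks}

\begin{itemize}
\item Theorem \ref{T:main} and the theorem of \cite{TY} do not imply one another. The latter allows any lattice and dimension, but requires a generic potential. The former allows any potential, but requires a generic planar lattice. In particular, we make no claim about the square or the hexagonal lattice itself. Proposition \ref{P:angle} and Lemma \ref{L:liouville} apply to these lattices too, but more than three waves can resonate at zero coupling.

\item We have not proved Theorem \ref{T:main} for $d\ge3$, apart from the edges covered by Theorem \ref{T:X}. Both propositions of Section \ref{S:where} rest on the fact that at most two waves resonate at the complex quasimomenta in question. This fails in higher dimensions.

\item Degenerate critical points of the form $s^3\pm y^2$ do not belong to $\cB$. They are never extrema, and we have not excluded them. Neither do we treat extrema at band crossings in the interior of the spectrum.
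\end{itemize}

\end{document}
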